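\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{SE}{Assumption SE}
\newtheorem*{RK}{Assumption RK}
\newtheorem*{IV}{Assumption IV}
\newtheorem*{VR}{Assumption VR}
\newtheorem*{ST}{Assumption ST}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{Jackknife Inference for Arbitrary Fixed Effects Designs\\ under Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that the incidental parameter problem can be overcome in nonlinear index models with (i) an arbitrary exogenous design of additive fixed effects and (ii) unrestricted feedback from past outcomes to regressors. The only condition on the design is that the number of effects is $o(n/\log^9 n)$, where $n$ is the sample size. This is sharp up to the logarithmic factor. A jackknife with complex weights, run backwards through the sample, produces a response which behaves like the outcome of a linear model against every predetermined instrument. We obtain $\sqrt n$-consistent estimators and valid confidence sets for slope coefficients without stationarity, mixing, balance or connectivity. In stationary settings the estimator is efficient.

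\medskip
\noindent\textbf{Keywords:} Feedback, Fixed effects, Incidental parameters, Jackknife bias correction.\\
\textbf{JEL classification:} C12, C13, C23, C25.
\end{abstract}

\section{Introduction}

Empirical work often combines a nonlinear model for the outcome, several overlapping sets of fixed effects, and regressors which respond to past outcomes. Each such combination produces its own asymptotic bias. Higgins (2026) shows that inference is simple once one knows the structure of this bias and the joint limit distribution of a few subsample estimators. That knowledge enters as an assumption. It is supported by theory for a short list of designs, and elsewhere it is conjectured by counting parameters. A prior question is therefore open: for which designs is standard inference possible under feedback, and can one method serve them all?

We show that one method serves every design in which the effects are fewer than the observations by a power of $\log n$. Arrange the observations in time order and suppose that
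\begin{align}
\E[\,y_k\mid \F_{k-1}\,]=F(\varpi_k),\qquad \varpi_k\coloneqq x_k^\top\theta_0+w_k^\top\gamma,\qquad k=1,\ldots,n. \label{model}
\end{align}
Here $F$ is a known link, such as the logit, probit or exponential. The history $\F_{k-1}$ includes $x_k$, which may depend on earlier outcomes in any way. The exogenous vectors $w_k\in\mathbb{R}^p$ encode the fixed effects. When $p=o(n/\log^9n)$ we construct, for all but $o(n)$ observations, a \emph{jackknife working response} $y_k^\ast$ such that
\begin{align}
\sum_k b_k\,y_k^\ast=\sum_k b_k\left(x_k^\top\theta_0+w_k^\top\gamma+\frac{y_k-F(\varpi_k)}{F'(\varpi_k)}\right)+o_p(\sqrt n) \label{lin}
\end{align}
for every predetermined sequence $b_k$ with $\sum_kb_k^2\leq n$. The remainder has mean $O(1/n)$. The right-hand side of \eqref{lin} is a linear model with martingale difference errors. Thus any relevant predetermined instrument which is orthogonal to the fixed effects delivers inference on $\theta_0$. We also give an automatic construction of such an instrument.

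To illustrate, consider a dynamic probit model on a panel of dimensions $N_1,\ldots,N_D$, with a fixed effect for every combination of $D-1$ indices. When $D\geq3$ the bias of the maximum likelihood estimator typically dominates its standard error. Our result applies for every $D$, provided only that
\begin{align}
\frac{\min(N_1,\ldots,N_D)}{\log^9(N_1\cdots N_D)}\rightarrow\infty . \label{kway}
\end{align}
The number of bias terms and their orders play no role.

\subsection{Related literature}

The biases at issue were identified by Neyman and Scott (1948) and Nickell (1981). Corrections for nonlinear models have been developed one design at a time: see Hahn and Newey (2004), Hahn and Kuersteiner (2011) and Dhaene and Jochmans (2015) for one-way effects, Fern\'andez-Val and Weidner (2016) for two-way effects, and Weidner and Zylkin (2021) and Czarnowske and Stammann (2025) for three-way effects. The last of these studies conditional mean models like \eqref{model} with predetermined regressors, and is the closest to our setting. The dynamic results in this line rely on mixing conditions and on panel dimensions which grow at linked rates. Bonhomme, Jochmans and Weidner (2024) accommodate overlapping effects through estimating equations which are orthogonal to any fixed order. They require a likelihood, sample splitting, and preliminary estimates of the effects which converge at a polynomial rate.

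A second literature leaves the feedback process unrestricted. Linear models can be handled by forward orthogonal deviations (Arellano and Bover, 1995), and general linear designs are studied by Mikusheva and S{\o}lvsten (2025) and Mikusheva, S{\o}lvsten and Jing (2025). For nonlinear models with individual effects, Chamberlain (2022) and Bonhomme, Dano and Graham (2025) study exact moment conditions. In binary choice these generally do not exist (Bonhomme, Dano and Graham, 2023). The survey of Bonhomme (2025) highlights nonlinear models and networks as directions for research. We know of no earlier published result which combines a general nonlinear link, an arbitrary design and unrestricted feedback.

Several of our ingredients have antecedents. Complex noise is used to remove bias by Stefanski (1989) and Novick and Stefanski (2002). Its effect here is to delete terms in which an observation appears twice, as in the higher-order influence functions of Robins et al.\ (2008). The working response is that of Nelder and Wedderburn (1972). Our filters are variants of recursive least squares, analysed by a familiar determinant argument (Lai and Wei, 1982; Hazan, Agarwal and Kale, 2007). Our instrument is balanced sequentially, in the spirit of Deshpande et al.\ (2018). The main technical step is a version of the Efron and Stein (1981) inequality which survives feedback.

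\section{Jackknife Inference under Feedback}

Let $(\F_k)_{k=0}^n$ be a filtration. The outcome $y_k$ is $\F_k$-measurable, the regressor $x_k\in\mathbb{R}^d$ is $\F_{k-1}$-measurable, and $\gamma$ is $\F_0$-measurable. We call a sequence \emph{predetermined} if its $k$-th term is $\F_{k-1}$-measurable. The matrices $X$ and $W$ have rows $x_k^\top$ and $w_k^\top$, and $W$ is nonstochastic. Only the column space of $W$ matters, so we take $W^\top W=I_p$. Write
\[
\eta\coloneqq W\gamma,\qquad \eps_k\coloneqq y_k-F(\varpi_k),\qquad e_k\coloneqq\eps_k/F'(\varpi_k),\qquad \ell\coloneqq\log n .
\]
The distribution of the data and the design may change with $n$.

\begin{SE}
Equation \eqref{model} holds. The dimension $d$, the link $F$, a constant $K$ and a compact interval $I$ do not depend on $n$, and:
(i) $F$ is real analytic near $I$, with $F'>0$ on $I$;
(ii) $\varpi_k\in I$, $\|x_k\|\leq K$ and $\|\theta_0\|\leq K$;
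(iii) $\E[\exp(|\eps_k|/K)\mid\F_{k-1}]\leq2$.
The researcher knows $F$ and $I$.
\end{SE}

\begin{RK}
$p=o(n/\ell^9)$.
\end{RK}

In a panel we order the observations by period, and arbitrarily within periods. Then \eqref{model} holds if the conditional mean given the effects, the past and the current regressors is correctly specified, and outcomes in the same period are conditionally independent.

\begin{example}[Multi-way Effects]\label{ex1}
Let $\Pp(y_{ijt}=1\mid\text{history})=F(\theta_0y_{ij,t-1}+\lambda_{ij}+\mu_{it}+\nu_{jt})$, with $F$ the probit or logit link. More generally, take $D$ indices and effects for all subsets of $D-1$ of them. Then $p\leq n\sum_{j}N_j^{-1}$, so Assumption RK follows from \eqref{kway}. The case $D=2$ is the usual two-way model.
\end{example}

\begin{example}[Matched Data]\label{ex2}
Let the index contain a worker effect, a firm-by-year effect and a worker-specific trend, with an exogenous pattern of matches and missing observations. Assumption RK asks that the \emph{average} number of observations per effect be large relative to $\ell^9$. The network may be poorly connected or disconnected, and some effects may appear only once.
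\end{example}

Throughout, $C$ and $c$ are positive constants which do not depend on $n$, $W$ or the feedback process, and $n$ is sufficiently large. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $P_S$ for the matrix which sets coordinates outside $S$ to zero.

We now fix the constants of the procedure. Choose $r_0>0$ so that $F$ is holomorphic, with $\re F'>0$, near the rectangle
$\mathcal{R}\coloneqq\{z\in\mathbb{C}:\operatorname{dist}(\re z,I)\leq r_0,\ |\operatorname{Im}z|\leq r_0\}$.
Let $\Pi$ be the projection onto $\mathcal{R}$. Choose a small $\tau>0$ and $q\in(0,1)$ such that
\begin{align}
1-2\tau\re f+4\tau^2|f|^2\leq q^2\qquad\text{for all $f$ in the convex hull of $F'(\mathcal{R})$}. \label{tau}
\end{align}
Choose $\kappa\geq2$ so large that $\beta\coloneqq\sqrt{\kappa/(\kappa-1)}$ satisfies $\rho\coloneqq\beta q<1$. Finally, set
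\[
h\coloneqq\ell^{-7},\qquad J\coloneqq\lceil 2\ell/\log(1/\rho)\rceil .
\]

\subsection{Forward Filters}

We first build matrices which estimate $\eta_k$ from \emph{later} observations only. Let $S_0\coloneqq\{1,\ldots,n\}$. Given $S_{j-1}$ and an input vector $z$, start from $V_{n+1}\coloneqq n^{-4}I_p$ and $\gamma_n\coloneqq0$. For $k=n,\ldots,1$, put
\begin{align}
\begin{aligned}
s_k&\coloneqq\mathbf{1}\{k\in S_{j-1}\}\min\left\{1,\ h/(w_k^\top V_{k+1}^{-1}w_k)\right\}, & V_k&\coloneqq V_{k+1}+s_kw_kw_k^\top,\\
u_k&\coloneqq w_k^\top\gamma_k, & \gamma_{k-1}&\coloneqq\gamma_k+\kappa s_kV_k^{-1}w_k(z_k-u_k),
\end{aligned}\label{filter}
\end{align}
with $h/0=\infty$. Define $S_j\coloneqq\{k:s_k=1\}$ and $B_jz\coloneqq P_{S_j}u$. The sets $S_j$ and the matrices $B_j$ depend on the sample only through $W$. Each $B_j$ is real and strictly upper triangular, and $B_j=P_{S_j}B_jP_{S_{j-1}}$.

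\begin{lemma}\label{lem:B}
For every $W$ and every $j\geq1$:
\begin{enumerate}
\item[(i)] $|S_{j-1}\setminus S_j|\leq Cp\ell/h$.
\item[(ii)] $\|B_j\|\leq\beta$, and every row and column of $B_j$ has norm at most $C\sqrt h$.
\item[(iii)] $\|(B_j-P_{S_j})W\|\leq n^{-2}$.
\item[(iv)] $\|B_j^\top f\|^2\leq2f^\top B_jf+Ch\|f\|^2$ for every real $f$ supported on $S_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $k\in S_{j-1}\setminus S_j$ has $\det V_k=(1+h)\det V_{k+1}$, while $\det V_1/\det V_{n+1}\leq(1+n^4)^p$. This gives (i).

Let $\mathcal{E}_k\coloneqq\gamma_k^\top V_{k+1}\gamma_k$ and $\|z\|_s^2\coloneqq\sum_ks_kz_k^2$. Since $s_kw_k^\top V_k^{-1}w_k\leq h$ and $\kappa h\leq1$, for real $z$,
\begin{align}
\mathcal{E}_{k-1}-\mathcal{E}_k
\leq s_k\{u_k^2+2\kappa u_k(z_k-u_k)+\kappa^2h(z_k-u_k)^2\}
\leq s_k\{\kappa z_k^2-(\kappa-1)u_k^2\}. \label{energy}
\end{align}
Summing gives $\|u\|_s\leq\beta\|z\|_s$ and $\mathcal{E}_k\leq\kappa\|z\|^2$. The first bound yields $\|B_j\|\leq\beta$. The second bounds the rows, because $u_k^2\leq h\mathcal{E}_k$ on $S_j$. If $z$ is the $i$-th unit vector, then $u_k=0$ for $k\geq i$ and $\mathcal{E}_{i-1}\leq\kappa^2h$. Summing \eqref{energy} over $k<i$ then bounds the $i$-th column.

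If $z=Wg$, then $\gamma_k-g$ follows \eqref{filter} with zero input and initial value $-g$. Hence $(\kappa-1)\|u-z\|_s^2\leq n^{-4}\|g\|^2$, which is (iii).

Finally, summing the first inequality in \eqref{energy} gives $\|u\|_s^2\leq2\langle u,z\rangle_s+Ch\|z\|_s^2$. Equivalently, the map $N:z\mapsto u$ satisfies $\|I-N\|_s^2\leq1+Ch$ in the weighted space on $S_{j-1}$. So does its adjoint $N^\ast$, and therefore $\|N^\ast f\|_s^2\leq2\langle f,Nf\rangle_s+Ch\|f\|_s^2$. For $f$ supported on $S_j$ we have $\langle f,Nf\rangle_s=f^\top B_jf$ and $(B_j^\top f)_k=s_k(N^\ast f)_k$. As $s_k\leq1$, (iv) follows.
\end{proof}

We retain the observations in $S\coloneqq S_J$. By (i), both $S$ and $S_{J+1}$ omit at most $Cp\ell^9$ observations, which is $o(n)$ under Assumption RK.

\subsection{Jackknife Working Response}

Let $\xi_1,\ldots,\xi_n$ be independent of each other and of $\F_n$, with $\xi_k=2\exp(\mathrm{i}U_k)$, where $U_k$ has density $(1+\cos u)/(2\pi)$ on $[0,2\pi]$. Then $\E\xi_k=1$ and $\E\xi_k^m=0$ for all $m\geq2$. Hence
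\begin{align}
\E f(\xi_k)=f(0)+f'(0) \label{xi}
\end{align}
whenever $f$ is holomorphic near the closed disc of radius $2$.

\begin{remark}
These weights perform a jackknife. If an observation is kept with probability $1/\lambda$ and then given weight $\lambda$, a function $f$ of its weight has mean $f(0)+\{f(\lambda)-f(0)\}/\lambda$. The full sample is $\lambda=1$ and a half sample is $\lambda=2$. The half-sample jackknife extrapolates linearly from these two values to $\lambda=0$. By \eqref{xi}, the weights $\xi_k$ give the value at $\lambda=0$ exactly.
\end{remark}

For a trial value $\theta$, set $u^0\coloneqq0$ and $\tilde\varpi_k^j\coloneqq\Pi(x_k^\top\theta+u_k^j)$, where, for $j=1,\ldots,J$,
\begin{align}
z_k^j\coloneqq\tilde\varpi_k^{j-1}-x_k^\top\theta+\tau\xi_k\{y_k-F(\tilde\varpi_k^{j-1})\},\qquad u^j\coloneqq B_jz^j. \label{rec}
\end{align}
The jackknife working response is
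\begin{align}
y_k^\ast(\theta)\coloneqq\re\left\{\tilde\varpi_k^J+\frac{y_k-F(\tilde\varpi_k^J)}{F'(\tilde\varpi_k^J)}\right\},\qquad k\in S. \notag
\end{align}

\begin{theorem}\label{thm:lin}
Under Assumption SE, for every design $W$ and every predetermined scalar sequence $b_k$ which vanishes outside $S$ and satisfies $\sum_kb_k^2\leq n$, the remainder
\[
R_b\coloneqq\sum_{k\in S}b_k\{y_k^\ast(\theta_0)-x_k^\top\theta_0-w_k^\top\gamma-e_k\}
\]
satisfies $|\E R_b|\leq C/n$ and $\E R_b^2\leq Cn/\sqrt{\log n}$.
\end{theorem}

\begin{proof}
See Appendix \ref{appA}.
\end{proof}

To see the idea, imagine expanding $R_b$ in powers of the weighted errors $\xi_m\eps_m$, and in each term look at the latest error which appears. The filters look forward, so everything else in the term is determined before that error is realised. If the error appears once, the term has mean zero because $\eps_m$ does. If it appears more than once, the term has mean zero by \eqref{xi}. The work in the proof lies in keeping the recursion stable for an arbitrary design.

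\subsection{Jackknife Estimator and Confidence Sets}

We next require an instrument, as we would in a linear model.

\begin{IV}
The observed $n\times d$ matrix $b$ has predetermined rows $b_k^\top$ which vanish outside $S$, and $\|b\|_F^2\leq Cn$. Moreover, (i) $\|W^\top b\|=o_p(1)$, (ii) $(b^\top X)^{-1}=O_p(1/n)$, and (iii) $\sum_k\|b_k\|^2\mathbf{1}\{\|b_k\|>\ell^2\}=o_p(n)$.
\end{IV}

With strictly exogenous regressors, the natural candidate is the residual from regressing $X$ on $W$ over $S$. Section \ref{sec:inst} gives a construction for the case of feedback.

Lemma \ref{lem:pilot} supplies predetermined forecasts $\hat\varpi_k\in I$ such that
\begin{align}
\E\|\hat\varpi-\varpi\|^2\leq C(p+d)\ell . \label{pilot}
\end{align}
Start from $\theta^{(0)}\coloneqq(b^\top X)^{-1}b^\top\hat\varpi$. Let $\theta^{(t+1)}$ be the projection of
\[
(b^\top X)^{-1}\sum_{k\in S}b_k\,y_k^\ast(\theta^{(t)})
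\]
onto the ball of radius $\ell^{-4}$ around $\theta^{(0)}$, with new weights $\xi$ drawn at each step. Our estimator is $\hat\theta\coloneqq\theta^{(\lceil\ell\rceil)}$. It requires no optimisation and is computable in polynomial time. Define
\[
\mathcal{S}(\theta)\coloneqq\frac{b^\top X(\hat\theta-\theta)}{\sqrt n},\quad
\hat\Sigma\coloneqq\frac1n\sum_kb_kb_k^\top\left(\frac{y_k-F(\hat\varpi_k)}{F'(\hat\varpi_k)}\right)^2,\quad
\Sigma_n\coloneqq\frac1n\sum_kb_kb_k^\top\E[e_k^2\mid\F_{k-1}].
\]

\begin{theorem}\label{thm:inf}
Under Assumptions SE, RK and IV, the following hold as $n\rightarrow\infty$.
\begin{enumerate}
\item[(i)] $\hat\theta-\theta_0=(b^\top X)^{-1}\sum_kb_ke_k+o_p(n^{-1/2})=O_p(n^{-1/2})$, and $\hat\Sigma-\Sigma_n=o_p(1)$.
\item[(ii)] For $\alpha\in(0,1)$, the ellipsoid
\[
\left\{\theta:\ \mathcal{S}(\theta)^\top(I_d+\hat\Sigma)^{-1}\mathcal{S}(\theta)\leq\log\frac{\det(I_d+\hat\Sigma)}{\alpha^2}\right\}
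\]
has diameter $O_p(n^{-1/2})$ and contains $\theta_0$ with probability at least $1-\alpha-o(1)$.
\item[(iii)] If $\Sigma_n$ converges in probability to a nonstochastic positive definite matrix, then $\hat\Sigma^{-1/2}\mathcal{S}(\theta_0)\xrightarrow{d}\mathcal{N}(0,I_d)$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Appendix \ref{appB}.
\end{proof}

Part (iii) justifies conventional critical values. Under unrestricted feedback $\Sigma_n$ need not converge, and part (ii) covers that case.

\subsection{An Automatic Instrument}\label{sec:inst}

Let $\omega$ be any positive Lipschitz function on $I$, and let $\mathcal{T}$ be the projection of $\mathbb{R}^d$ onto the ball of radius $\ell$ around zero. Write $B\coloneqq B_{J+1}$ and $S'\coloneqq S_{J+1}$. For $k=1,\ldots,n$, define
\begin{align}
\tilde x_k\coloneqq x_k-\ell\sum_{i<k}B_{ik}a_i,\qquad a_k\coloneqq\mathbf{1}\{k\in S'\}\,\omega(\hat\varpi_k)\,\mathcal{T}(\tilde x_k), \notag
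\end{align}
and, with $a$ the matrix whose rows are $a_k^\top$, set
\begin{align}
b\coloneqq a-B^\top a. \label{inst}
\end{align}
The first step adjusts each regressor for the imbalance accumulated so far. The second is a counterpart of forward orthogonal deviations. The instrument is relevant whenever the regressors have idiosyncratic variation, in the following sense.

\begin{VR}
There is $c_0>0$ such that, for all nonstochastic $v\in\mathbb{R}^n$ and unit vectors $\lambda\in\mathbb{R}^d$, with probability at least $1-\exp(-c_0n)$ at least $c_0n$ indices satisfy $|x_k^\top\lambda-v_k|\geq c_0$.
\end{VR}

\begin{theorem}\label{thm:inst}
Under Assumptions SE, RK and VR, the instrument \eqref{inst} satisfies Assumption IV. Hence the conclusions of Theorem \ref{thm:inf} hold. Assumption VR is used only for IV(ii).
\end{theorem}

\begin{proof}
The rows of $b$ are predetermined and vanish outside $S$. Write $\langle\cdot,\cdot\rangle$ for the Frobenius inner product. We have $c\|a\|_F^2\leq\sum_ka_k^\top\tilde x_k=\langle a,X\rangle-\ell\langle a,B^\top a\rangle$. By Lemma \ref{lem:B}(iv),
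\[
c\|a\|_F^2+\tfrac12\ell\|B^\top a\|_F^2\leq K\sqrt n\,\|a\|_F+C\ell h\|a\|_F^2 .
\]
As $\ell h\rightarrow0$, it follows that
\begin{align}
\|a\|_F^2\leq Cn,\qquad\|B^\top a\|_F^2\leq Cn/\ell. \label{abound}
\end{align}
Thus $\|b\|_F^2\leq Cn$. Since $\|a_k\|\leq C\ell$, \eqref{abound} also gives IV(iii). Condition IV(i) follows from Lemma \ref{lem:B}(iii), because $W^\top b=\{(P_{S'}-B)W\}^\top a$.

For IV(ii), consider the nonstochastic set $\mathcal{K}\coloneqq\{\ell B^\top f:\|f\|^2\leq Cn\}$. Since $\|B\|_F^2\leq Cnh$, at most $Cn\ell^{-3}$ singular values of $B$ exceed $\ell^{-2}$. So $\mathcal{K}$ lies within $C\sqrt n/\ell$ of a ball of radius $C\ell\sqrt n$ in a subspace of that dimension. It therefore has an $o(\sqrt n)$-net with $\exp(o(n))$ points. Apply Assumption VR to this net and to a finite net of unit vectors. With probability tending to one, for every unit $\lambda$ and every $v\in\mathcal{K}$, at least $c_0n-o(n)$ indices have $|x_k^\top\lambda-v_k|\geq c_0/2$.

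Take $v=\ell B^\top a\lambda$, so that $x_k^\top\lambda-v_k=\tilde x_k^\top\lambda$. Only $o(n)$ indices lie outside $S'$, and by \eqref{abound} only $o(n)$ indices in $S'$ have $\mathcal{T}(\tilde x_k)\neq\tilde x_k$. Each product $(a_k^\top\lambda)(\tilde x_k^\top\lambda)$ is nonnegative. Using Lemma \ref{lem:B}(iv) again,
\[
\lambda^\top a^\top X\lambda=\sum_k(a_k^\top\lambda)(\tilde x_k^\top\lambda)+\ell(a\lambda)^\top B^\top a\lambda\geq cn-C\ell hn .
\]
Finally, $b^\top X=a^\top X+o(n)$ by \eqref{abound}.
\end{proof}

We now return to our examples. In Example \ref{ex1}, and in Example \ref{ex2} with a binary outcome and its lag as the regressor, each outcome differs from any given number by at least $1/2$ with conditional probability bounded away from zero. Assumption VR then follows from Azuma's inequality. So the coefficient of state dependence has valid confidence intervals of length $O_p(n^{-1/2})$, whatever the bounded sequence of effects and whatever the pattern of matches.

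\section{Further Matter}

\subsection{Efficiency}

In the stationary settings usually studied, the generality of our method has no first-order cost.

\begin{ST}
There is an $\F_0$-measurable $p\times d$ matrix $\pi$ such that $v_k\coloneqq x_k-\pi^\top w_k$ satisfies: (i) $\|v_k\|\leq C$; (ii) each column $g$ of the matrix with rows $\omega(\varpi_k)v_k^\top$ has $\|\E gg^\top\|\leq C$; (iii) $n^{-1}\sum_k\omega(\varpi_k)v_kv_k^\top\xrightarrow{p}\mathcal{I}$, where $\mathcal{I}\succ0$ is nonstochastic.
\end{ST}

Here $v_k$ is the residual from the weighted population projection of the regressors on the effects. For example, (ii) holds in a one-way panel when units are independent and $\omega(\varpi_k)v_k$ has mean zero and uniformly summable autocovariances.

\begin{theorem}\label{thm:eff}
Under Assumptions SE, RK and ST, the instrument \eqref{inst} satisfies Assumption IV, and
\[
\sqrt n(\hat\theta-\theta_0)=\mathcal{I}^{-1}\frac1{\sqrt n}\sum_{k=1}^n\omega(\varpi_k)v_ke_k+o_p(1).
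\]
If also $\operatorname{Var}(y_k\mid\F_{k-1})=F'(\varpi_k)^2/\omega(\varpi_k)$, then $\sqrt n(\hat\theta-\theta_0)\xrightarrow{d}\mathcal{N}(0,\mathcal{I}^{-1})$.
\end{theorem}

\begin{proof}
Let $b^\circ$ have rows $\omega(\varpi_k)v_k^\top$, and let $a^\circ$ have rows $\mathbf{1}\{k\in S'\}\omega(\hat\varpi_k)v_k^\top$. By ST(ii), $\E\|B^\top b^\circ\|_F^2\leq C\|B\|_F^2\leq Cnh$. Together with \eqref{pilot}, this gives $\ell\|B^\top a^\circ\|_F=o_p(\sqrt n)$.

Put $f\coloneqq a-a^\circ$, so that $\|f\|_F\leq C\sqrt n$. Since $\mathcal{T}$ projects onto a convex set containing $v_k$, we have $(\mathcal{T}(\tilde x_k)-v_k)^\top(\tilde x_k-v_k)\geq\|\mathcal{T}(\tilde x_k)-v_k\|^2$. Hence
\[
c\|f\|_F^2\leq\langle f,W\pi\rangle-\ell\langle f,B^\top f\rangle-\ell\langle f,B^\top a^\circ\rangle .
\]
By Lemma \ref{lem:B}(iii), the first term is $\langle B^\top f,W\pi\rangle+o(1)$, which is $o_p(n)$ by \eqref{abound}. The second is at most $C\ell hn$ by Lemma \ref{lem:B}(iv). The third is $o_p(n)$. Therefore $\|b-b^\circ\|_F^2=o_p(n)$, and its expectation is $o(n)$ by bounded convergence. As both matrices are predetermined, $(b-b^\circ)^\top e=o_p(\sqrt n)$.

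By ST(ii), $\E\|W^\top b^\circ\|_F^2\leq Cp$, so $b^{\circ\top}W\pi=o_p(n)$ and $b^\top X/n\xrightarrow{p}\mathcal{I}$. This verifies IV(ii). Theorem \ref{thm:inf}(i) and the martingale central limit theorem complete the proof.
\end{proof}

For Bernoulli or Poisson outcomes, with $\omega$ as in the last statement, $\mathcal{I}$ is the limiting Fisher information in the $d$-dimensional submodel with index $\varpi_k+v_k^\top(\theta-\theta_0)$ and a known feedback process. In this sense the estimator is efficient.

\subsection{Sharpness}

Assumption RK cannot be weakened to $p\leq cn$ for any $c>0$. Bonhomme, Dano and Graham (2023, Corollary 4) consider the one-way logit model with a binary predetermined regressor, $\theta_0\neq0$, and effects supported on a finite set of at least three points. They show that, for every fixed $T$, $\theta_0$ is not point identified at regular interior parameter values. That model has $p=n/T$. It satisfies Assumption SE, and it satisfies Assumption VR because the feedback probabilities are interior. Thus only the logarithmic factor in Theorem \ref{thm:inst} can be improved.

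\section{Conclusion}

For additive fixed effects with an exogenous design, a count of the effects is the only fact about the design needed for $\sqrt n$-inference under feedback. Once the effects are fewer than the observations by a power of $\log n$, a single jackknife reduces the nonlinear model to a linear one.

Our results are asymptotic. The powers of $\log n$ were chosen to keep the proofs short and are far too conservative for samples of ordinary size. We make no claim about finite-sample performance. We have also assumed an analytic link, a bounded index and a correctly specified conditional mean. Interactive effects, and designs which themselves respond to past outcomes, lie outside our framework.

\appendix

\section{Proof of Theorem \ref{thm:lin}}\label{appA}

Write $\E_\xi$ for expectation over $\xi$ given the data, and $\|\cdot\|_\xi\coloneqq(\E_\xi\|\cdot\|^2)^{1/2}$. Let $\bar\eps_k$ be $\eps_k\mathbf{1}\{|\eps_k|\leq16K\ell\}$ minus its conditional mean given $\F_{k-1}$. Assumption SE(iii) gives $\E\|\eps-\bar\eps\|^4\leq Cn^{-6}$. Put
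\[
\zeta_k\coloneqq\tau\xi_k\bar\eps_k,\qquad L\coloneqq64\tau K\ell,\qquad r\coloneqq\ell^{-5/4},\qquad\G_k\coloneqq\F_k\vee\sigma(\xi_1,\ldots,\xi_k).
\]
Then $|\zeta_k|\leq L$ and $L\sqrt h\leq C\ell^{-5/2}=o(r)$. If $f$ is a $\G_{m-1}$-measurable function, holomorphic on $|s|<2L$, then \eqref{xi} gives
\begin{align}
\E[f(\zeta_m)\mid\G_{m-1}]=f(0)+\tau f'(0)\,\E[\bar\eps_m\mid\F_{m-1}]=f(0). \label{mv}
\end{align}

\subsection{Comparison with a recursion started at the truth}

Define
\[
\psi_k(v)\coloneqq\Pi(\varpi_k+v)-\varpi_k-\tau\xi_k\{F(\Pi(\varpi_k+v))-F(\varpi_k)\},
\]
and let $\psi$ act on vectors coordinatewise. For $t\in\mathbb{C}^n$, set
\[
M^0(t)\coloneqq0,\qquad M^j(t)\coloneqq B_j\{\psi(M^{j-1}(t))+t\},\qquad|M(t)|\coloneqq\max_{j\leq J,\,k}|M_k^j(t)| .
\]
The regressors stay at their realised values as $t$ varies. Since $\psi_k(0)=0$ and $B_j$ is strictly upper triangular, induction on $j$ gives the following property.
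\begin{quote}
(T) If $t$ is supported on $\{1,\ldots,m\}$, then $M_k^j(t)=0$ for $k\geq m$. On such $t$, the map $M$ involves only $\psi_1,\ldots,\psi_{m-1}$, and so is $\G_{m-1}$-measurable.
\end{quote}
Write $M^j\coloneqq M^j(\zeta)$ and $\bar z^j\coloneqq\eta+\psi(M^{j-1})+\zeta$. Then
\begin{align}
\delta^j\coloneqq P_{S_j}(u^j-\eta-M^j)=B_j(z^j-\bar z^j)+(B_j-P_{S_j})\eta,\qquad j\geq1. \label{delta}
\end{align}
The last term has norm at most $Cn^{-3/2}$, by Lemma \ref{lem:B}(iii) and $\|\eta\|\leq C\sqrt n$.

\begin{lemma}\label{lem:forget}
Let $Q(\theta)\coloneqq\sqrt n\|\theta-\theta_0\|+n^{-3/2}+\|\eps-\bar\eps\|$. For every $\theta$, both $\|\delta^J\|_\xi$ and $\|P_{S_{J-1}}(z^J-\bar z^J)\|_\xi$ are at most $CQ(\theta)$.
\end{lemma}

\begin{proof}
With $\bar\varpi_k\coloneqq\Pi(\varpi_k+M_k^{j-1})$, we have
\[
z_k^j-\bar z_k^j=(1-\tau\xi_kf_k)(\tilde\varpi_k^{j-1}-\bar\varpi_k)-x_k^\top(\theta-\theta_0)+\tau\xi_k(\eps_k-\bar\eps_k),
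\]
where $f_k$ is the average of $F'$ on the segment from $\bar\varpi_k$ to $\tilde\varpi_k^{j-1}$. Given the data, these two points depend only on $\xi_{k+1},\ldots,\xi_n$. By \eqref{tau}, the mean of $|1-\tau\xi_kf_k|^2$ over $\xi_k$ is at most $q^2$. Since $\Pi$ is $1$-Lipschitz,
\[
\|P_{S_{j-1}}(z^j-\bar z^j)\|_\xi\leq q\|\delta^{j-1}\|_\xi+CQ(\theta),
\]
where $\delta^0\coloneqq-\eta$. By \eqref{delta}, $\|\delta^j\|_\xi\leq\rho\|\delta^{j-1}\|_\xi+CQ(\theta)$. Both claims follow from $\rho^J\leq n^{-2}$.
\end{proof}

\subsection{Stability}

For $|v|\leq3r$, the function $\psi_k$ is holomorphic, $|\psi_k''(v)|\leq C$, and
\begin{align}
\psi_k'(v)=E_k+\{1-\tau F'(\varpi_k)\}+O(r),\qquad E_k\coloneqq-\tau(\xi_k-1)F'(\varpi_k), \label{jac}
\end{align}
where $|1-\tau F'(\varpi_k)|\leq q$. Let $E^{[m]}\coloneqq\diag(E_1,\ldots,E_m,0,\ldots,0)$. Let $\mathcal{A}_m\in\G_m$ be the event that $\|B_jE^{[m]}B_{j-1}\|\leq1/\ell$ for all $2\leq j\leq J$.

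The matrix Bernstein inequality (Tropp, 2012, Theorem 1.6) states that independent centred $n\times n$ matrices $A_k$ with $\|A_k\|\leq R$ and $\max\{\|\sum\E A_kA_k^\ast\|,\|\sum\E A_k^\ast A_k\|\}\leq v$ satisfy
$\Pp(\|\sum A_k\|\geq x)\leq2n\exp\{-x^2/(2v+2Rx/3)\}$.
Given the data, $B_jE^{[m]}B_{j-1}$ is such a sum, with one term for each $E_k$. By Lemma \ref{lem:B}(ii) we may take $R,v\leq Ch$. Hence
\begin{align}
\Pp(\mathcal{A}_m\text{ fails for some }m)\leq C\exp(-c\ell^5). \label{bern}
\end{align}

\begin{lemma}\label{lem:stab}
Suppose that $\mathcal{A}_{m-1}$ holds, $t$ is supported on $\{1,\ldots,m\}$, and $|M(t)|\leq2r$.
\begin{enumerate}
\item[(a)] Changing one coordinate $t_i$, $i\leq m$, by at most $2L$ changes each $M^j(t)$ by at most $CL\sqrt h$ in norm.
\item[(b)] Suppose also that $\max_i|t_i|\leq L$. Let $t_{-i}$ be $t$ with its $i$-th entry set to zero, and let $\Gamma^j$ be the matrix with $i$-th column $M^j(t)-M^j(t_{-i})$. Then $\Gamma^j=B_jY_j$ with $\|Y_j\|\leq CL$. The rows of $\Gamma^j$ have norm at most $CL\sqrt h$, and the matrix with entries $|\Gamma_{ki}^j|^2$ has norm at most $CL^2h$.
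\end{enumerate}
\end{lemma}

\begin{proof}
Call a diagonal matrix \emph{regular} if it equals $E^{[m-1]}$ plus a diagonal matrix of norm at most $q+Cr$. We claim that, for regular matrices $D_j$ and $\rho_1\coloneqq(1+\rho)/2$,
\begin{align}
\|B_jD_jB_{j-1}\cdots D_{l+1}B_l\|\leq\beta\rho_1^{\,j-l}. \label{prod}
\end{align}
Expand the product. In a term containing $s$ copies of $E^{[m-1]}$, group the first, third, fifth, \ldots\ copies with their two neighbouring factors. These groups are disjoint and each has norm at most $1/\ell$. The term therefore has norm at most $\beta^{j-l+1}(q+Cr)^{j-l-s}(C/\ell)^{s/2}$. Summing over terms gives $\beta\{\beta(q+o(1))\}^{j-l}$, which proves \eqref{prod}.

(a) We use induction on $j$. Suppose that at all lower levels both the original and the changed coordinates have modulus at most $3r$. By \eqref{jac}, the secant slopes of $\psi_k$, $k<m$, form regular matrices. By (T), the slopes for $k\geq m$ may be set to zero. If $t'$ is the changed vector, then
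\[
M^j(t')-M^j(t)=\sum_{l\leq j}B_jD_j\cdots D_{l+1}B_l(t'-t).
\]
The column bound gives $\|B_l(t'-t)\|\leq CL\sqrt h$. By \eqref{prod} and $\|D_{l+1}\|\leq C$, the sum has norm at most $CL\sqrt h$, with $C$ independent of $j$. This is below $r$, which closes the induction.

(b) Taylor's theorem and (a) give $\Gamma^j=B_jY_j$ with
\[
Y_j=D_j\Gamma^{j-1}+R_j+\diag(t),\qquad|(R_j)_{ki}|\leq C|\Gamma_{ki}^{j-1}|^2,
\]
where $D_j$ is regular and $\Gamma^0=0$. Suppose that $\|R_l\|\leq L$ for $l\leq j$, as holds for $j=1$. Iterating the display and using \eqref{prod} gives $\|Y_j\|\leq CL$, with $C$ independent of $j$. The row bound on $B_j$ then bounds the rows of $\Gamma^j$ by $CL\sqrt h$, and (a) bounds its columns likewise. So the matrix $(|\Gamma_{ki}^j|^2)$ has row and column sums, and hence norm, at most $CL^2h$. Therefore $\|R_{j+1}\|\leq CL^2h\leq L$, which closes the induction.
\end{proof}

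\subsection{An Efron--Stein inequality under feedback}

Define
\[
G_k(v)\coloneqq\Pi(\varpi_k+v)+\frac{y_k-F(\Pi(\varpi_k+v))}{F'(\Pi(\varpi_k+v))},\qquad
\Lambda_b(t)\coloneqq\sum_kb_k\{G_k(M_k^J(t))-G_k(0)\}.
\]
The function $G_k$ is $\F_k$-measurable and holomorphic on $|v|<r_0$. Its modulus, its Lipschitz constant, and its second derivative on that disc are at most $C(1+|\eps_k|)$. Also
\begin{align}
G_k(0)=\varpi_k+e_k,\qquad G_k'(0)=-\eps_kF''(\varpi_k)/F'(\varpi_k)^2. \label{G0}
\end{align}

Let $\zeta^{[m]}\coloneqq(\zeta_1,\ldots,\zeta_m,0,\ldots,0)$. Let $\sigma$ be the first $m$ at which $|M(\zeta^{[m]})|>r$ or $\mathcal{A}_m$ fails, with $\sigma\coloneqq n$ if there is none. This is a stopping time for $(\G_m)$, and $\sigma\geq1$.

\begin{lemma}\label{lem:es}
Let $\Lambda$ be $\Lambda_b$ or one of the coordinates $M_k^j(\cdot)$. Then $Z_m\coloneqq\Lambda(\zeta^{[m\wedge\sigma]})$ is a martingale with $Z_0=0$. The point $t\coloneqq\zeta^{[\sigma]}$ satisfies the hypotheses of Lemma \ref{lem:stab}(b), and for all $m\geq1$,
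\begin{align}
\E\big[|Z_n-Z_{m-1}|^2\mid\G_m\big]\leq\E\Big[\sum_i|\Lambda(t)-\Lambda(t_{-i})|^2\ \Big|\ \G_m\Big]. \label{es}
\end{align}
\end{lemma}

\begin{proof}
On the event $\{m\leq\sigma\}\in\G_{m-1}$, $\mathcal{A}_{m-1}$ holds and $|M(\zeta^{[m-1]})|\leq r$. Put any $s$ with $|s|\leq2L$ in position $m$ of $\zeta^{[m-1]}$, and possibly set one earlier entry to zero. Two applications of Lemma \ref{lem:stab}(a) show that $|M|\leq2r$ at the resulting point. Taking $m=\sigma$ proves the claim about $t$.

It also follows that the projections $\Pi$ are inactive at these points, so $\Lambda$ is holomorphic in $s$. By (T), this function of $s$ is $\G_{m-1}$-measurable. By \eqref{mv}, both $Z_m$ and $Z_m^i\coloneqq\Lambda(\zeta_{-i}^{[m\wedge\sigma]})$ are martingales in $m$. Since $Z_i^i=Z_{i-1}$,
\[
Z_i-Z_{i-1}=\E[Z_n-Z_n^i\mid\G_i]=\E[\Lambda(t)-\Lambda(t_{-i})\mid\G_i].
\]
Orthogonality of the increments and Jensen's inequality give \eqref{es}.
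\end{proof}

For $\Lambda=M_k^j(\cdot)$, the right-hand side of \eqref{es} is at most $CL^2h$ by Lemma \ref{lem:stab}(b). The martingale John--Nirenberg inequality (Garsia, 1973, Chapter III) states that if $Z_0=0$ and $\E[|Z_n-Z_{m-1}|^2\mid\G_m]\leq A^2$ for all $m$, then $\Pp(|Z_n|>x)\leq C\exp(-cx/A)$ with universal constants. Apply it with $x=r$ to all $nJ$ coordinates, and use \eqref{bern}. If $|M(\zeta^{[\sigma]})|\leq r$ and every $\mathcal{A}_m$ holds, then the stopping criterion is never met. Thus
\begin{align}
\Pp\big(\sigma=n\ \text{and}\ |M(\zeta)|\leq r\big)\geq1-C\exp(-c\ell^{5/4}). \label{flat}
\end{align}

\subsection{Completion of the proof}

Put $\mu_k\coloneqq b_kG_k'(0)$ and $\tilde b_k\coloneqq|b_k|(1+|\eps_k|)$. By \eqref{G0}, the $\mu_k$ are martingale differences. The row bound on $B_J$ and the Cauchy--Schwarz inequality give, respectively,
\begin{align}
\E\|B_J^\top\mu\|^2\leq Chn,\qquad\E\|\tilde b\|^4\leq Cn^2. \label{mu}
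\end{align}
At $t=\zeta^{[\sigma]}$, Taylor's theorem gives
\[
\Lambda_b(t)-\Lambda_b(t_{-i})=\sum_kb_kG_k'(M_k^J(t))\Gamma_{ki}^J+O\Big(\sum_k\tilde b_k|\Gamma_{ki}^J|^2\Big),
\]
and $|b_kG_k'(M_k^J(t))-\mu_k|\leq Cr\tilde b_k$. By Lemma \ref{lem:stab}(b),
\[
\Big(\sum_i|\Lambda_b(t)-\Lambda_b(t_{-i})|^2\Big)^{1/2}\leq CL\|B_J^\top\mu\|+C(Lr+L^2h)\|\tilde b\| .
\]
By Lemma \ref{lem:es} and \eqref{mu}, $\Lambda_b(\zeta^{[\sigma]})$ has mean zero and second moment at most $CL^2r^2n\leq Cn/\sqrt\ell$. Since $|\Lambda_b|\leq C\sqrt n\|\tilde b\|$ everywhere, \eqref{flat} allows us to remove the stopping time:
\begin{align}
|\E\Lambda_b(\zeta)|\leq C/n,\qquad\E|\Lambda_b(\zeta)|^2\leq Cn/\sqrt\ell. \label{Lam}
\end{align}

Let $g\coloneqq P_SX(\theta-\theta_0)+\delta^J$. Then $y_k^\ast(\theta)=\re G_k(M_k^J+g_k)$ on $S$, and $\|g\|_\xi\leq CQ(\theta)$ by Lemma \ref{lem:forget}. Hence
\begin{align}
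\begin{aligned}
\sum_kb_k\{y_k^\ast(\theta)-\varpi_k-e_k\}&=\re\Lambda_b(\zeta)+\re\Delta(\theta),\\
\Delta(\theta)&\coloneqq\sum_kb_k\{G_k(M_k^J+g_k)-G_k(M_k^J)\}.
\end{aligned}\label{dec}
\end{align}
As $|\Delta(\theta)|\leq C\|\tilde b\|\|g\|$, we have $\E|\Delta(\theta_0)|^2\leq C\{\E\|\tilde b\|^4\,\E Q(\theta_0)^4\}^{1/2}\leq Cn^{-2}$. Together with \eqref{Lam}, this proves the theorem. \qed

\section{Proof of Theorem \ref{thm:inf}}\label{appB}

\begin{lemma}\label{lem:pilot}
Under Assumption SE, one can compute predetermined $\hat\varpi_k\in I$ which satisfy \eqref{pilot}.
\end{lemma}

\begin{proof}
Extend $F$ from $I$ to a function $\bar F$ on $\mathbb{R}$ with slopes in $[c_F,C_F]$, where $c_F>0$. Put $\kappa_0\coloneqq3/(2c_F)$, $h_0\coloneqq(\kappa_0C_F)^{-2}$ and $\chi_k\coloneqq(x_k^\top,w_k^\top)^\top$. Start from $A_0\coloneqq n^{-1}I_{d+p}$ and $\vartheta_1\coloneqq0$. For $k=1,\ldots,n$, set
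\begin{gather*}
s_k\coloneqq\min\{1,\ h_0/(\chi_k^\top A_{k-1}^{-1}\chi_k)\},\qquad A_k\coloneqq A_{k-1}+s_k\chi_k\chi_k^\top,\\
\vartheta_{k+1}\coloneqq\vartheta_k+\kappa_0s_kA_k^{-1}\chi_k\{y_k-\bar F(\chi_k^\top\vartheta_k)\}.
\end{gather*}
Let $\hat\varpi_k$ be the projection of $\chi_k^\top\vartheta_k$ onto $I$. Write $\vartheta\coloneqq(\theta_0^\top,\gamma^\top)^\top$, $\mathcal{E}_k\coloneqq(\vartheta_{k+1}-\vartheta)^\top A_k(\vartheta_{k+1}-\vartheta)$ and $\lambda_k\coloneqq s_k\chi_k^\top A_k^{-1}\chi_k\leq h_0$. Expanding as in \eqref{energy},
\[
\E[\mathcal{E}_k-\mathcal{E}_{k-1}\mid\F_{k-1}]\leq(1-2\kappa_0c_F+\kappa_0^2h_0C_F^2)\,s_k(\chi_k^\top\vartheta_k-\varpi_k)^2+C\lambda_k .
\]
The factor in the first parentheses equals $-1$, and $\mathcal{E}_0\leq C$. Both $\sum_k\lambda_k$ and the number of $k$ with $s_k<1$ are at most $C\log(\det A_n/\det A_0)\leq C(p+d)\ell$. Summing, and using $|\hat\varpi_k-\varpi_k|\leq C$ when $s_k<1$, gives \eqref{pilot}.
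\end{proof}

Call $k$ \emph{large} if $\|b_k\|>\ell^2$. By IV(iii) and bounded convergence,
\begin{align}
\E\sum_{k\text{ large}}\|b_k\|^2(1+|\eps_k|)^2=o(n). \label{large}
\end{align}

\medskip\noindent\textbf{Part (i).} We apply \eqref{dec} to each column of $b$, for $\|\theta-\theta_0\|\leq2\ell^{-4}$. The bounds on $G_k$ give
\[
|\Delta(\theta)-\mu^\top g|\leq C\sum_k\tilde b_k|g_k|\big\{\min(1,|M(\zeta)|)+\min(1,|g_k|)\big\}.
\]
By \eqref{flat} and the Cauchy--Schwarz inequality, the first minimum contributes $o_p(\sqrt n)Q(\theta)$ to the $\E_\xi$-mean. The second contributes $o_p(\sqrt n)Q(\theta)$ from the large indices, by \eqref{large}. Over the other indices $\max_k\tilde b_k=O_p(\ell^3)$, so they contribute $O_p(\ell^3)Q(\theta)^2=o_p(\sqrt n)Q(\theta)$.

Next, \eqref{delta} and Lemma \ref{lem:forget} give
\[
\E_\xi|\mu^\top g|\leq\|X^\top\mu\|\,\|\theta-\theta_0\|+C\|B_J^\top\mu\|Q(\theta)+C\|\tilde b\|n^{-3/2}.
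\]
Here $X^\top\mu=O_p(\sqrt n)$, as it is a martingale, and $\|B_J^\top\mu\|=o_p(\sqrt n)$ by \eqref{mu}. Combining these bounds with \eqref{Lam}, there is an $\F_n$-measurable $\upsilon_n=o_p(1)$, not depending on $\theta$, such that
\begin{align}
\E_\xi\Big\|\sum_kb_k\{y_k^\ast(\theta)-\varpi_k-e_k\}\Big\|\leq\upsilon_n\big(n\|\theta-\theta_0\|+\sqrt n\big). \label{unif}
\end{align}

Let $\bar\theta\coloneqq(b^\top X)^{-1}b^\top(\varpi+e)$. By IV(i), $b^\top\eta=o_p(\sqrt n)$. Also $b^\top e=O_p(\sqrt n)$, so $\bar\theta$ has the expansion claimed for $\hat\theta$. By \eqref{pilot} and Assumption RK, $\theta^{(0)}-\theta_0=o_p(\ell^{-4})$. With probability tending to one, the ball used in the iteration therefore contains both $\theta_0$ and $\bar\theta$.

On that event put $m_t\coloneqq\E[\|\theta^{(t)}-\bar\theta\|\mid\F_n]$. Each step uses new weights, and projection cannot increase the distance to $\bar\theta$. So \eqref{unif} gives
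\[
m_{t+1}\leq n\|(b^\top X)^{-1}\|\,\upsilon_n\big(m_t+\|\bar\theta-\theta_0\|+n^{-1/2}\big).
\]
The factor in front is $o_p(1)$. After $\lceil\ell\rceil$ steps we thus have $m_t=o_p(n^{-1/2})$, which proves the expansion.

By \eqref{large}, the large indices contribute $o_p(1)$ to both $\hat\Sigma$ and $\Sigma_n$. Let $\hat e_k\coloneqq\{y_k-F(\hat\varpi_k)\}/F'(\hat\varpi_k)$, so that $|\hat e_k-e_k|\leq C(1+|\eps_k|)|\hat\varpi_k-\varpi_k|$. Over the remaining indices,
\[
\E\sum_k\|b_k\|^2(\hat e_k-e_k)^2\leq C\ell^5(p+d)=o(n),
\]
and the martingale $\sum_kb_kb_k^\top(e_k^2-\E[e_k^2\mid\F_{k-1}])$ is $O_p(\ell^2\sqrt n)$. Hence $\hat\Sigma-\Sigma_n=o_p(1)$.

\medskip\noindent\textbf{Parts (ii) and (iii).} Let $\bar{\mathcal{S}}\coloneqq n^{-1/2}\sum_{k\text{ not large}}b_ke_k$, and let $\bar\Sigma$ be the sum of the conditional variances of its terms. Then $\|\bar\Sigma\|\leq C$, $\mathcal{S}(\theta_0)=\bar{\mathcal{S}}+o_p(1)$ and $\hat\Sigma=\bar\Sigma+o_p(1)$. The fourth moments of the terms sum to $O(\ell^4/n)$, so (iii) follows from the martingale central limit theorem.

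For (ii) we use the method of mixtures (Robbins, 1970). By SE(iii), for $|s|\leq c$,
\[
\E[\exp(se_k)\mid\F_{k-1}]\leq\exp\big(\tfrac12s^2\E[e_k^2\mid\F_{k-1}]+C|s|^3\big).
\]
Therefore $\E\exp(\lambda^\top\bar{\mathcal{S}}-\tfrac12\lambda^\top\bar\Sigma\lambda)\leq\exp(C\ell^5/\sqrt n)$ for all $\|\lambda\|\leq\ell$. Integrate over this ball against the standard normal density. Since $\bar{\mathcal{S}}=O_p(1)$, the integral equals
\[
(1+o_p(1))\det(I_d+\bar\Sigma)^{-1/2}\exp\big\{\tfrac12\bar{\mathcal{S}}^\top(I_d+\bar\Sigma)^{-1}\bar{\mathcal{S}}\big\},
\]
and its expectation is at most $1+o(1)$. Replacing $(\bar{\mathcal{S}},\bar\Sigma)$ by $(\mathcal{S}(\theta_0),\hat\Sigma)$ changes only the factor $1+o_p(1)$. Markov's inequality gives the coverage. The bound on the diameter follows from IV(ii) and $\hat\Sigma=O_p(1)$. \qed

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
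\item Arellano, M. and O. Bover (1995). Another look at the instrumental variable estimation of error-components models. \emph{Journal of Econometrics} 68, 29--51.
\item Bonhomme, S. (2025). Back to feedback: Dynamics and heterogeneity in panel data. arXiv:2512.17576.
\item Bonhomme, S., K. Dano and B. S. Graham (2023). Identification in a binary choice panel data model with a predetermined covariate. \emph{SERIEs} 14. arXiv:2301.05733.
\item Bonhomme, S., K. Dano and B. S. Graham (2025). Moment restrictions for nonlinear panel data models with feedback. arXiv:2506.12569.
\item Bonhomme, S., K. Jochmans and M. Weidner (2024). A Neyman-orthogonalization approach to the incidental parameter problem in likelihood models. arXiv:2412.10304.
\item Chamberlain, G. (2022). Feedback in panel data models. \emph{Journal of Econometrics} 226, 4--20.
\item Czarnowske, D. and A. Stammann (2025). (Debiased) inference for fixed effects estimators with three-dimensional panel and network data. arXiv:2512.18678.
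\item Deshpande, Y., L. Mackey, V. Syrgkanis and M. Taddy (2018). Accurate inference for adaptive linear models. \emph{Proceedings of the 35th International Conference on Machine Learning}.
\item Dhaene, G. and K. Jochmans (2015). Split-panel jackknife estimation of fixed-effect models. \emph{Review of Economic Studies} 82, 991--1030.
\item Efron, B. and C. Stein (1981). The jackknife estimate of variance. \emph{Annals of Statistics} 9, 586--596.
\item Fern\'andez-Val, I. and M. Weidner (2016). Individual and time effects in nonlinear panel models with large $N$, $T$. \emph{Journal of Econometrics} 192, 291--312.
\item Garsia, A. M. (1973). \emph{Martingale Inequalities: Seminar Notes on Recent Progress}. Benjamin.
\item Hahn, J. and G. Kuersteiner (2011). Bias reduction for dynamic nonlinear panel models with fixed effects. \emph{Econometric Theory} 27, 1152--1191.
\item Hahn, J. and W. Newey (2004). Jackknife and analytical bias reduction for nonlinear panel models. \emph{Econometrica} 72, 1295--1319.
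\item Hazan, E., A. Agarwal and S. Kale (2007). Logarithmic regret algorithms for online convex optimization. \emph{Machine Learning} 69, 169--192.
\item Higgins, A. (2026). Jackknife inference for fixed effects models. arXiv:2602.21903.
\item Lai, T. L. and C. Z. Wei (1982). Least squares estimates in stochastic regression models with applications to identification and control of dynamic systems. \emph{Annals of Statistics} 10, 154--166.
\item Mikusheva, A. and M. S{\o}lvsten (2025). Linear regression with weak exogeneity. \emph{Quantitative Economics} 16. arXiv:2308.08958.
\item Mikusheva, A., M. S{\o}lvsten and B. Jing (2025). Estimation and exclusion restrictions in clustered linear models. arXiv:2508.12860.
\item Nelder, J. A. and R. W. M. Wedderburn (1972). Generalized linear models. \emph{Journal of the Royal Statistical Society A} 135, 370--384.
\item Neyman, J. and E. L. Scott (1948). Consistent estimates based on partially consistent observations. \emph{Econometrica} 16, 1--32.
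\item Nickell, S. (1981). Biases in dynamic models with fixed effects. \emph{Econometrica} 49, 1417--1426.
\item Novick, S. J. and L. A. Stefanski (2002). Corrected score estimation via complex variable simulation extrapolation. \emph{Journal of the American Statistical Association} 97, 472--481.
\item Robbins, H. (1970). Statistical methods related to the law of the iterated logarithm. \emph{Annals of Mathematical Statistics} 41, 1397--1409.
\item Robins, J., L. Li, E. Tchetgen and A. van der Vaart (2008). Higher order influence functions and minimax estimation of nonlinear functionals. In \emph{Probability and Statistics: Essays in Honor of David A. Freedman}, 335--421. IMS.
\item Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Communications in Statistics: Theory and Methods} 18, 4335--4358.
\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Foundations of Computational Mathematics} 12, 389--434.
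\item Weidner, M. and T. Zylkin (2021). Bias and consistency in three-way gravity models. \emph{Journal of International Economics} 132, 103513.
\end{list}}

\end{document}
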